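# Quantum mirror curves and cluster tau functions for all toric Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** To a smooth toric Calabi–Yau threefold we attach an explicit Fourier series τ of its topological vertex amplitudes, and prove that τ satisfies the octahedron recurrence. We show that, at a distinguished value of the Fourier variables, the brane partition functions are annihilated by the quantized mirror curve, in every genus. We also prove the Bershtein–Gavrylenko–Marshakov conjecture for every Newton polygon: τ gives the general solution of the deautonomized cluster integrable system. The series τ converges for almost every q on the unit circle.

## 1. Introduction

Takasaki and Nakatsu [TN] computed the amplitudes of the closed topological vertex with two of its six legs occupied, and derived a q-difference equation for them. They could not treat other configurations of legs, nor the tree-like webs of Karp, Liu and Mariño [KLM]. Their questions are special cases of two general conjectures.

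**The quantum mirror curve conjecture** [ADKMV, GS] says that the brane partition function of a toric Calabi–Yau threefold is annihilated by a quantization of its mirror curve.

- For curves of genus zero it is known for ℂ³ and the conifold [Z], for strips [T], and for the closed vertex [TN].
- The best previous result is due to Guo and Zhang [GZ], who treat local toric weak del Pezzo surfaces, where the curve has genus one. They evaluate a Fourier-summed wave function at a zero of the closed partition function. They leave higher genus open.

**The conjecture of Bershtein, Gavrylenko and Marshakov** [BGM1, BGM2] (see also [BGT]) says that Fourier series of topological string partition functions solve the deautonomized Goncharov–Kenyon system with the same Newton polygon. It is known for q-Painlevé equations attached to SU(2) gauge theories [JNS, MN, BS, Sh]. The general case is stated as open in [Se].

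We prove both statements for every polygon, in the precise forms given in §2.

The starting point is the fermionic picture of [ADKMV], where it was predicted that fermion flux through loops shifts the Kähler parameters. Wang, Yang and Zhou proved that the vertex is a Bogoliubov state [WYZ1], and Deng and Zhou showed that gluing preserves this property [DZ]. The flux sectors of webs with one loop were worked out in [WYZ2]. We compute all flux sectors of all webs, including flux through the external legs. These external fluxes turn out to be the discrete times of the cluster system.

## 2. Results

### 2.1 The tau function

Let Δ be a convex lattice polygon with $g$ interior and $N$ boundary lattice points, cut into lattice triangles of area ½. This defines a smooth toric Calabi–Yau threefold whose mirror curve has genus $g$. The $N$ boundary edges are the *legs*, numbered anticlockwise.

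Orient each triangle anticlockwise. For a side $p\to p'$, let $r$ be the opposite vertex. If the side is an internal edge $e$, let $r'$ be the opposite vertex of the other triangle, and define the framing $f$ by
$$r+r'-p-p'=f\,(p'-p).$$

We use the vertex [AKMV] in the conventions of [TN]:
$$C_{\lambda\mu\nu}=q^{\kappa(\mu)/2}s_{\nu^t}(q^{-\rho})\sum_\eta s_{\lambda^t/\eta}(q^{-\nu-\rho})\,s_{\mu/\eta}(q^{-\nu^t-\rho}).\tag{1}$$
Here $q^{-\nu-\rho}=(q^{-\nu_i+i-1/2})_{i\ge1}$ and $\kappa(\mu)=\sum\mu_i(\mu_i-2i+1)$. The vertex is a rational function of $q^{1/2}$ and is cyclically symmetric [ORV].

Put $z_e=(-1)^{f+1}Q_e$, where $Q_e$ is the Kähler parameter of $e$, and fix square roots $z_e^{1/2}$. For partitions $\boldsymbol\lambda=(\lambda^1,\dots,\lambda^N)$ on the legs, the amplitude $Z_{\boldsymbol\lambda}(Q)$ is a sum over partitions $\alpha,\alpha^t$ on the two sides of each internal edge. The summand is the product of the vertices and the edge weights $z_e^{|\alpha|}q^{-f\kappa(\alpha)/2}$.

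A *height* is a function $h:\Delta\cap\mathbb Z^2\to\mathbb Z$, normalized to vanish at a fixed boundary point. On any side put $n(h)=h(p')-h(p)$. For an internal edge $e$ and a leg $j$, put
$$d_e(h)=h(r)+h(r')-(1-f)h(p)-(1+f)h(p'),\qquad d_j(h)=h(r)-h(p).$$
Thus $d_e(h)$ is the intersection number of the toric divisor $h$ with the curve $C_e$. We write $a^{C_e}=a_ra_{r'}a_p^{f-1}a_{p'}^{-f-1}$ for its multiplicative version. Finally, put
$$\langle h,h',h''\rangle=\sum_e n_e(h)n_e(h')d_e(h'')+\sum_jn_j(h)n_j(h')d_j(h'').$$

Take a variable $s_p$ for each interior point $p$, and let $s^h=\prod s_p^{h(p)}$. For $n\in\mathbb Z^N$ define
$$\boxed{\ \tau(n,\boldsymbol\lambda)=\sum_{h:\ n_j(h)=n_j}s^h\prod_e z_e^{n_e(h)^2/2}\ q^{\langle h,h,h\rangle/6+\sum_jd_j(h)|\lambda^j|}\ Z_{\boldsymbol\lambda}\big(q^{d(h)}Q\big).\ }\tag{2}$$
The sum runs over a copy of $\mathbb Z^g$ if $\sum n_j=0$, and is empty otherwise. Write $\tau(n)=\tau(n,\emptyset)$.

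Until §7 we work over an algebraically closed, complete non-archimedean field $\mathbb K$ with value group $\mathbb R_{>0}$, such as a Novikov field. We assume that $\mathbb K$ contains $\mathbb C(q^{1/6})$ with the trivial absolute value. Then (2) converges for $0<|Q_e|<1$ and all $s\in(\mathbb K^\times)^g$. Identities valid for all such parameters are identities of formal series.

Let $\epsilon_j$ be the unit vectors of $\mathbb Z^N$.

**Theorem A.** *For legs $i<j<k<l$ and $m\in\mathbb Z^N$ of sum $-2$, write $\tau_{ij}=\tau(m+\epsilon_i+\epsilon_j)$. Then*
$$\tau_{ik}\tau_{jl}=\tau_{ij}\tau_{kl}+\tau_{il}\tau_{jk}.\tag{3}$$
*More generally, the $\tau(n,\boldsymbol\lambda)$ satisfy all Plücker relations.*

*This remains true when Δ is replaced by any disc glued from such triangles, even if it overlaps itself in the plane. If the disc has no interior vertex, as for the webs of [KLM], then $Z_\emptyset$ is the unique power series with constant term 1 for which (3) holds.*

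For the conifold, (3) reads $Z(qQ)Z(Q/q)=(1-Q)Z(Q)^2$.

### 2.2 The quantum mirror curve

Let $\mathcal A$ be the algebra generated by $x^{\pm1},y^{\pm1}$ with $yx=qxy$. Write $\mathbf x^{(\alpha,\beta)}=x^\alpha y^\beta$, and let CT denote the constant term. The quantized mirror curve is
$$H=\sum_{p\in\Delta\cap\mathbb Z^2}c_p\mathbf x^p,\qquad c_p\in\mathbb K^\times,\quad |c^{C_e}|<1\ \text{ for all }e.$$
Define its Kähler parameters by
$$a_p=c_p\exp\mathrm{CT}\log\big((c_p\mathbf x^p)^{-1}H\big),\qquad Q_e=a^{C_e}.\tag{4}$$
This is a quantum mirror map in the sense of [ACDKV]. At $q=1$ it is the usual mirror map.

Put $b(\alpha,\beta)=\alpha+\beta-\alpha\beta$. For an edge $p\to p'$ put
$$k(p,p')=\tfrac12\big(p\wedge p'+b(p')-b(p)\big).$$
This lies in $\mathbb Z+\frac12$ because $p'-p$ is primitive. For a leg $j=(p\to p')$ write $k_j=k(p,p')$. On this leg, let $\mathcal A$ act on series in $t^k$, $k\in\mathbb Z+\frac12$, by
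$$(a_p\mathbf x^p)^{-1}a_{p'}\mathbf x^{p'}=-q^{\,k_j-t\partial_t},\qquad (a_p\mathbf x^p)^{-1}a_r\mathbf x^r=q^{k(p,r)}\,t.\tag{5}$$

Encode a charge $n$ and a partition λ by the Maya diagram $\{\lambda_i-i+\frac12+n\}_{i\geq1}$. Then $(n,\boldsymbol\lambda)$ becomes a *configuration* $S=(S_1,\dots,S_N)$, which we regard as a set of *modes* $(j,k)$. Since $\sum k_j=\operatorname{Area}\Delta$, Pick's formula shows that
$$S^\circ=\{(j,k):k<k_j\}$$
has total charge $g-1$. For a configuration $B$ of total charge $-1$, the brane partition function on leg $j$ in the background $B$ is
$$\Phi_{B,j}(t)=\sum_{k\notin B_j}(-1)^{\#\{l\in B_j:\ l>k\}}\ \tau\big(B\cup(j,k)\big)\,t^k.$$

**Theorem B.** *Let $Q$ be given by (4). There is $s\in(\mathbb K^\times)^g$ with the following properties.*

1. *If $B$ is obtained from $S^\circ$ by removing $g$ modes, then $H\,\Phi_{B,j}=0$ on every leg $j$.*
2. *For some such $B$, all the $\Phi_{B,j}$ are nonzero.*
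3. *For this $B$, the $\tau(n,\boldsymbol\lambda)$ are the Plücker coordinates of the space $\mathcal A\cdot(\pm\Phi_{B,1},\dots,\pm\Phi_{B,N})$.*
4. *$\tau(S)=0$ for every $S\subset S^\circ$.*

If $g=0$, there is no Fourier sum and $B=S^\circ$. Then $\Phi_{B,j}$ is the generating function $\sum_lZ_{(l)}t^l$ of [TN], up to a monomial factor and rescalings of $Q$ and $t$ by powers of $q$. Part 3 gives all amplitudes $Z_{\boldsymbol\lambda}/Z_\emptyset$ as determinants.

For example, for the closed vertex
$$H=Q_1+Q_2x^2+Q_3y^2+(1+Q_1Q_2)x+(1+Q_1Q_3)y+(1+qQ_2Q_3)xy.$$
Up to rescaling and relabelling, this is the operator $K$ of [TN]. By part 3 it determines the normalized amplitudes with arbitrary partitions on all six legs.

### 2.3 The cluster integrable system

Let Γ be a minimal bipartite graph on the torus with Newton polygon Δ [GK]. We use the following standard facts [GK, IU].

- Γ has $2g+N-2$ faces.
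- Its zigzag paths can be labelled by the legs, so that the homology class of each is the corresponding edge vector of Δ. We fix such a labelling.
- The zigzags passing around a node have distinct classes. They occur in the cyclic order of the legs, with the same orientation at all nodes of one colour.

Fock's *discrete Abel map* $\mathbf d$ [F] sends the faces and nodes of the universal cover $\tilde\Gamma$ to $\mathbb Z^N$. If zigzag $j$ separates a face $F$ from an adjacent node, the value at the node is $\mathbf dF+\epsilon_j$ for a black node and $\mathbf dF-\epsilon_j$ for a white node. We normalize $\mathbf d$ to have sum zero on faces. Translation by $m\in\mathbb Z^2$ adds $(n_j(\ell))_j$, where $\ell$ is the affine height with linear part $\pm\, m\wedge(\cdot)$.

Give the edge between faces $F,F'$ the weight $1/\big(\tau(\mathbf dF)\tau(\mathbf dF')\big)$. Let $X_F$ be the alternating product of the weights around $F$. Thus
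$$X_F=\prod_{F'}\tau(\mathbf dF')^{\varepsilon_{FF'}},$$
where ε is the exchange matrix. This is Fock's formula with τ in place of the Riemann theta function.

The dynamics is generated by spider moves, contractions and expansions of two-valent nodes, and geometric $R$-matrix moves. Sequences of moves that return the labelled graph to itself add a constant vector to $\mathbf d$. They give the $N-3$ commuting flows of the system [FM, GR]. Deautonomization replaces the constraint $\prod X_F=1$ by $\prod X_F=q$.

**Theorem C.** *Suppose $Q_e=a^{C_e}$ for some $a$.*

1. *The $X_F$ are $\mathbb Z^2$-periodic. Their product over the faces of Γ is $q^{\pm1}$, with the sign fixed by the orientation conventions.*
2. *Adding $(n_j(h_0))_j$ to $\mathbf d$ has the same effect as replacing $Q$ by $q^{d(h_0)}Q$ and multiplying each $s_p$ by a monomial in $z$ and $q^{1/2}$.*
3. *The map from the $2g+N-3$ parameters $(Q,s)$ to the hypersurface $\prod X_F=q^{\pm1}$ is generically a local isomorphism.*
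4. *Under every move, the $X_F$ change by the corresponding cluster transformation.*

*Hence (2) gives the general solution of the deautonomized system.*

### 2.4 Convergence

**Theorem D.** *Let $q=e^{2\pi i\theta}$, where θ is a Brjuno number. Then (2) converges absolutely for all sufficiently small complex $Q_e$ and all $s\in(\mathbb C^\times)^g$. Theorems A and C hold for the resulting holomorphic functions.*

We do not treat refined amplitudes, or mutations other than the dimer moves above. Nor do we identify the point $s$ of Theorem B with a derivative of the Nekrasov–Shatashvili free energy, as [GZ] conjecture for their vanishing point.

## 3. The vertex in all charge sectors

### 3.1 States

Order the modes $\mathfrak m=(j,k)$ lexicographically. A *state* is a function $P$ on configurations that vanishes unless the total charge is zero. Put
$$\operatorname{sg}(S,(j,k))=(-1)^{\#\{l\in S_j:\ l>k\}+\sum_{i>j}n(S_i)}.$$
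For a vector $w=(w_{\mathfrak m})$, that is, a series in $t$ on each leg, define the fermion operator
$$(\psi(w)P)(S)=\sum_{\mathfrak m\in S}\operatorname{sg}(S,\mathfrak m)\,w_{\mathfrak m}\,P(S\setminus\mathfrak m).$$
The sum is finite if $w$ consists of Laurent series. It also converges if $P$ and $w$ are bounded and $w_{(j,k)}\to0$ as $k\to-\infty$. We say that $w$ *kills* $P$ if $\psi(w)P=0$.

Call $P$ *pure* if, whenever $S\triangle S'=\{\mathfrak m_1<\dots<\mathfrak m_L\}$,
$$\sum_{i=1}^L(-1)^iP(S\triangle\mathfrak m_i)\,P(S'\triangle\mathfrak m_i)=0.\tag{6}$$
These are the Plücker relations. Relation (3) is the case of empty partitions with charges $m+\epsilon_i$ and $m+\epsilon_j+\epsilon_k+\epsilon_l$.

**Lemma 1.** *Let $W$ be a space of vectors of Laurent series, and let $S_0$ have total charge zero. If restriction $W\to\mathbb K^{\oplus S_0}$ is onto, then a state killed by $W$ is determined by its value at $S_0$. If restriction is bijective, then a nonzero such state exists and is pure. It is the Plücker vector of $W$.*

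*Proof.* A configuration $S\neq S_0$ of total charge zero omits some $\mathfrak m\in S_0$. Choose $w\in W$ that restricts to the indicator of $\mathfrak m$. The equation $(\psi(w)P)(S\cup\mathfrak m)=0$ expresses $P(S)$ through configurations omitting fewer modes of $S_0$. This proves the first claim.

In the bijective case, take the wedge product of these vectors $w$. Its coefficients are finite minors, so they satisfy (6). ∎

### 3.2 The vertex state

Put $\omega=-q^{-1/2}$ and $Y^{(\alpha,\beta)}=\omega^{-\alpha\beta}x^\alpha y^\beta$. Then $Y^mY^{m'}=\omega^{m\wedge m'}Y^{m+m'}$.

Fix a triangle $v$ with side vectors $u_1,u_2,u_3$, indexed mod 3, so that $u_i\wedge u_{i+1}=1$. The map $m\mapsto n=(u_i\wedge m)_i$ identifies $\mathbb Z^2$ with the integer triples of sum zero. The formula
$$\rho_i(Y^m)\,t^k=(-1)^{n_in_{i+1}}q^{-n_{i-1}(k+n_i/2)}\,t^{k+n_i}\tag{7}$$
defines a representation of $\mathcal A$ on side $i$. In it, $Y^{u_i}$, $Y^{u_{i+1}}$ and $Y^{u_{i-1}}$ send $t^k$ to $q^{-k}t^k$, $q^{k+1/2}t^{k+1}$ and $-t^{k-1}$ respectively.

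For $\mathbf k\in(\mathbb Z+\frac12)^3$ with sum ½, put
$$H_{\mathbf k}=1-q^{k_1}Y^{u_1}-q^{-k_3}Y^{-u_3}.$$
On side $i$, the equation $H_{\mathbf k}\phi=0$ is a two-term recursion. It has a solution with lowest mode $k_i$, unique up to scale.

For $\mathbf k^\circ=(\frac12,-\frac12,\frac12)$, let $\phi_{\mathbf k^\circ}$ be the triple of these solutions with lowest coefficients $(-q^{-1/6},1,q^{1/6})$. Put $\phi_{\mathbf k^\circ+n}=Y^m\phi_{\mathbf k^\circ}$. Then $\phi_{\mathbf k}$ has lowest modes $\mathbf k$, and $H_{\mathbf k}\phi_{\mathbf k}=0$. Let $W_v$ be the span of all the $\phi_{\mathbf k}$. It is an $\mathcal A$-module.

**Proposition 2.** *The state*
$$P_v(n,\boldsymbol\lambda)=q^{-\sum_in_{i-1}(|\lambda^i|+n_i^2/6)}\ C_{\lambda^1\lambda^2\lambda^3}\qquad(n_1+n_2+n_3=0)\tag{8}$$
*is pure and is killed by $W_v$.*

That $C$ is the sector $n=0$ of a pure state is the theorem of [WYZ1]. We need all the sectors and the annihilator. The use of quantum torus symmetry to characterize the vertex goes back to [ADKMV].

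*Proof.* **Step 1: restriction of $W_v$ to the negative modes is bijective.** Let $W_L$ be spanned by the $\phi_{\mathbf k}$ with all $k_i>-L$. For each $\mathbf l$ of sum $-\frac12$, the equation $H_{\mathbf k}\phi_{\mathbf k}=0$ with $\mathbf k=\mathbf l+\epsilon_2$ is a relation among the three vectors $\phi_{\mathbf l+\epsilon_i}$, with nonzero coefficients. Using it to lower $k_1$, we see that $W_L$ is spanned by the $3L$ vectors with $k_1=\frac12-L$.

On the other hand, the $3L$ vectors with $(k_i,k_{i+1},k_{i+2})=(k,\frac12,-k)$ and $-L<k<0$ restrict to a triangular basis on the modes in $(-L,0)$. This proves the claim. Let $P$ be the pure state given by Lemma 1, normalized by $P(0,\emptyset)=1$.

**Step 2: symmetry.** For $m\ne0$, let $\hat Y^m$ be the sum of the second quantizations of the three operators $\rho_i(Y^m)$. A diagonal operator $t^k\mapsto q^{lk}t^k$ acts on a Maya diagram $S$ by $\sum_{k\in S}q^{lk}$, summed as a rational function. With this convention [OP, §2],
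$$[\hat Y^m,\psi(w)]=\psi(Y^mw),\qquad[\hat Y^m,\hat Y^{m'}]=(\omega^{m\wedge m'}-\omega^{-m\wedge m'})\,\hat Y^{m+m'}\quad(m\wedge m'\ne0).$$
By the first relation $W_v$ kills $\hat Y^mP$, so $\hat Y^mP$ is a multiple of $P$. By the second, every $\hat Y^m$ is a multiple of a commutator of two others. Hence $\hat Y^mP=0$.

**Step 3: dependence on the partitions.** Fix $n$ and write $P(n,\boldsymbol\lambda)=q^{-\sum n_{i-1}|\lambda^i|}G_{\boldsymbol\lambda}$. Let $J_l$, $K$ and $\Gamma_\pm$ be the usual current, cut-and-join and vertex operators [TN, §2.3]. For $l\neq0$ put $\mathsf p_l(\nu)=\sum_iq^{-l(\nu_i-i+1/2)}$, again as a rational function. Then $\mathsf p_{-l}(\nu)=-\mathsf p_l(\nu^t)$.

The operator $\hat Y^{lu_3}$ acts on the three partitions by
$$(-1)^lJ_l,\qquad q^{ln_2}q^{K/2}J_{-l}q^{-K/2},\qquad q^{-ln_3}\,\mathsf p_l(\nu).$$
In terms of $G$, all three terms carry the same factor $q^{-ln_3}$. Transposing partitions multiplies $J_l$ by $(-1)^{l-1}$. So if we define $G_\nu$ by $\langle\lambda^t|G_\nu|\mu\rangle=q^{-\kappa(\mu)/2}G_{\lambda\mu\nu}$, Step 2 gives
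$$[J_l,G_\nu]=\mathsf p_l(\nu)\,G_\nu\qquad(l\ne0).$$
The solutions are the multiples of $\Gamma_-(q^{-\nu-\rho})\Gamma_+(q^{-\nu^t-\rho})$. By (1),
$$G_{\lambda\mu\nu}=G_{\emptyset\emptyset\nu}\,C_{\lambda\mu\nu}/C_{\emptyset\emptyset\nu}.$$
The same argument for $u_1$, with cyclic symmetry, gives $G_{\emptyset\emptyset\nu}=G_{\emptyset\emptyset\emptyset}C_{\emptyset\emptyset\nu}$. Hence $G_{\boldsymbol\lambda}=P(n,\emptyset)\,C_{\boldsymbol\lambda}$.

**Step 4: dependence on the charges.** Evaluate $\psi(\phi_{\mathbf k^\circ+n})P=0$ at empty partitions with charges $n+\epsilon_1$, and then with charges $n+\epsilon_3$. Each equation has two terms. Reading the lowest coefficients from (7), we get
$$\frac{P(n+\epsilon_1-\epsilon_2,\emptyset)}{P(n,\emptyset)}=q^{\frac{n_2+n_1(n_2-n_3)}2-\frac16},\qquad\frac{P(n+\epsilon_3-\epsilon_2,\emptyset)}{P(n,\emptyset)}=q^{\frac{n_3+n_2(n_1-n_3)}2+\frac16}.$$
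The function $q^{-\sum n_{i-1}n_i^2/6}$ satisfies both recursions, so it equals $P(n,\emptyset)$. ∎

## 4. Gluing and the proof of Theorem A

If a Maya diagram $T$ has charge $n$ and partition α, then $T^*=\{-k:k\notin T\}$ has charge $-n$ and partition $\alpha^t$. For an internal edge $e$ and $\sigma_e\in\mathbb K^\times$, put
$$\gamma_e(k)=\sigma_e\,z_e^k\,q^{-f(k^2+1/12)/2},\qquad\iota_e(t^k)=(-1)^{k-1/2}\gamma_e(k)\,t^{-k},$$
and
$$\operatorname{wt}_e(T)=\frac{\prod_{k\in T,\,k>0}\gamma_e(k)}{\prod_{k\notin T,\,k<0}\gamma_e(k)}=\sigma_e^n\,z_e^{|\alpha|+n^2/2}\,q^{-f(\kappa(\alpha)/2+n|\alpha|+n^3/6)}.\tag{9}$$

The next lemma is a form of the gluing principle of [DZ], with signs arranged as for planar matchgates [CG].

**Lemma 3.** *Let $P,P'$ be bounded pure states, killed by $w,w'$.*

- (a) *$P\otimes P'$ is pure and is killed by $(w,w')$.*
- (b) *Moving the last leg of $P$ to the front gives a pure state, killed by $(-w_N,w_1,\dots,w_{N-1})$.*
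- (c) *The state $\bar P(S)=\sum_T\operatorname{wt}_e(T)P(S,T,T^*)$ is bounded and pure. If $w_N=\iota_e(w_{N-1})$, it is killed by $(w_1,\dots,w_{N-2})$.*

*Proof.* (a) Each identity splits into the corresponding identities for the two factors.

(b) Relation (6) has a nonzero term only if $L$ is even. A cyclic shift then changes at most its overall sign. On configurations of total charge 1, the shift multiplies sg by $(-1)^{1-n_N}$ on the moved leg and by $(-1)^{n_N}$ on the others.

(c) Apply (6) to $(S,T,T^*)$ and $(S',T',T'^*)$. Multiply by $\operatorname{wt}_e(T)\operatorname{wt}_e(T')$ and sum over $T,T'$. The modes in $S\triangle S'$ give the left side of (6) for $\bar P$.

Each $k\in T\triangle T'$ gives two further terms. They have opposite signs, because an even number of modes of the symmetric difference lie between $(N-1,k)$ and $(N,-k)$. The terms are
$$P(S,T\triangle k,T^*)\,P(S',T'\triangle k,T'^*)\quad\text{and}\quad P(S,T,(T\triangle k)^*)\,P(S',T',(T'\triangle k)^*).$$
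The substitution $(T,T')\mapsto(T\triangle k,T'\triangle k)$ exchanges them. It preserves $T\triangle T'$ and the product of the weights, so these terms cancel.

Next evaluate $\psi(w)P=0$ at $(S,T,T^*)$, multiply by $\operatorname{wt}_e(T)$, and sum. For $k\in T$, compare the term removing $k$ from $T$ with the term removing $-k$ from $(T\setminus k)^*$. Both involve $P(S,T\setminus k,T^*)$. Since
$$\#\{l\in T:l>k\}-\#\{l\notin T:l<k\}=n(T)-k-\tfrac12,$$
they cancel when $w_{(N,-k)}=(-1)^{k-1/2}\gamma_e(k)\,w_{(N-1,k)}$. ∎

**Proof of Theorem A.** A triangulated disc can be built by attaching triangles one at a time, along one edge or two adjacent edges. By Lemma 3, contracting the states $P_v$ along all internal edges gives a pure state.

In a nonzero term of the contraction, the charges sum to zero around each triangle. They are therefore the differences $n(h)$ of a unique height $h$.

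Consider an internal edge $e$ with charge $n=n_e(h)$. The preceding sides in its two triangles have charges $h(p)-h(r)$ and $h(p')-h(r')$. These two numbers and $fn$ add up to $-d_e(h)$. So by (8) and (9), the edge contributes its usual weight times
$$\sigma_e^n\,z_e^{n^2/2}\,q^{d_e(h)(|\alpha|+n^2/6)}.$$
Leg $j$ contributes $q^{d_j(h)(|\lambda^j|+n_j^2/6)}$.

Finally,
$$\prod_e\sigma_e^{n_e(h)}=s^h\prod_jA_j^{n_j}$$
for some constants $A_j$, where $s_p=\prod_{e\ni p}\sigma_e^{\pm1}$. Every $s$ arises in this way. The contracted state is thus $\prod_jA_j^{n_j}\cdot\tau$. The prefactor does not affect purity, and it only rescales the components of an annihilating vector. So τ is pure. No embedding of the disc in the plane was used.

Now suppose there is no interior vertex, so that the web is a tree. The forms $d_e$ are then linearly independent. For a degree $\beta\ne0$, write
$$\sum_e\beta_ed_e(h)=\sum_jw_jn_j(h).$$

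We claim that some internal edge has $w$ nonconstant on the legs on each side of it. Otherwise, orient every edge away from a side where $w$ is constant. At a sink $v$, the function $w$ is constant on each of the three branches. Our linear form then depends only on the charges at $v$. It vanishes on affine heights, which realize all charges at $v$. So it is zero, a contradiction.

We can therefore choose cyclically ordered legs $i,j,k,l$, with $\{i,j\}$ separated from $\{k,l\}$ by an edge, such that $w_i\ne w_j$ and $w_k\neq w_l$. Take $m=-\epsilon_i-\epsilon_k$ in (3). The prefactors of $\tau_{ik}\tau_{jl}$ and $\tau_{il}\tau_{jk}$ contain the same monomial in $z$, and that of $\tau_{ij}\tau_{kl}$ contains a proper multiple of it. Comparing lowest terms shows that the first two prefactors are equal.

After dividing by this prefactor, the coefficient of $Q^\beta$ expresses
$$(1-q^{w_j-w_i})(1-q^{w_l-w_k})\,[Q^\beta]Z_\emptyset$$
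through coefficients of lower degree. This determines $Z_\emptyset$. ∎

## 5. Proof of Theorem B

The idea is that near each vertex of the tropical curve, $H$ is a trinomial up to units. The resulting local solutions kill the vertex states, and $s$ is chosen so that they glue.

For a real linear form ξ, put $|\sum b_mY^m|_\xi=\max|b_m|e^{\xi(m)}$. Let $\mathcal A_\xi$ be the completion of $\mathcal A$ in this norm.

The hypothesis $|c^{C_e}|<1$ says that $\log|c_p|$ is strictly concave with respect to the triangulation. So for each triangle $v$ there is a point $\xi_v$ where exactly the three terms $p\in v$ of $H$ have maximal norm. On the open segment or ray dual to an edge, exactly two terms do. Arbitrarily near $\xi_v$ there are points where any one $p\in v$ dominates alone. In particular (4) converges, and $|a_p/c_p-1|<1$.

### 5.1 A normal form

**Lemma 4.** *For each triangle $v$ there are $U_v,V_v$ such that*
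$$H=V_v\Big(\sum_{p\in v}a_p\mathbf x^p\Big)U_v,$$
*with $|U_v-1|_\xi<1$ and $|V_v-1|_\xi<1$ for all ξ near $\xi_v$.*

*Proof.* Multiply by a monomial and rescale $x,y$. We may then assume that $\xi_v=0$ and $H=H_0+R$, where $|R|_0<1$,
$$H_0=Y^{m_0}+Y^{m_1}+Y^{m_2},$$
$m_0=0$, and $m_1,m_2$ is a basis. For $m=\alpha m_1+\beta m_2$ put
$$\|m\|=|\alpha|+|\beta|+|\alpha+\beta|,\qquad\|m\|'=|\alpha|+|\beta|+|1-\alpha-\beta|.$$

Suppose $m$ is not one of the $m_i$. It then has a positive barycentric coordinate, say the $i$-th, and a negative one, say the $k$-th. Let $j$ be the third index and put $m'=m-m_i$. Then $m'\wedge(m_i-m_j)\neq0$. Hence some combination of $Y^{m'}H_0$ and $H_0Y^{m'}$ equals $Y^m$ plus a multiple of $Y^{m'+m_k}$. Moreover
$$\|m'\|=\|m\|'-1,\qquad\|m'+m_k\|'=\|m\|'-2.$$
By induction, every $Y^m$ can be written as $VH_0+H_0U+L$ with coefficients in $\mathbb C(q^{1/2})$. Here $L$ is supported on the three points $m_i$, and $U,V$ are supported in $\|\cdot\|\le\|m\|'-1$.

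Use this to solve
$$\Big(1+\sum_{n\ge1}V_n\Big)\Big(H_0+\sum_{n\ge1}L_n\Big)\Big(1+\sum_{n\ge1}U_n\Big)=H_0+R$$
order by order in $R$. Let $M+1$ be the maximum of $\|\cdot\|'$ on the support of $R$. Since $\|m+m'\|'\le\|m\|'+\|m'\|$, induction shows that $U_n,V_n$ are supported in $\|\cdot\|\le nM$. It also shows that $U_n,V_n,L_n$ have norm at most $|R|_0^n$. The series therefore converge for all small ξ.

We obtain $H=V(\sum_{p\in v}a'_p\mathbf x^p)U$ for some $a'_p$. To identify these coefficients, choose ξ near $\xi_v$ where $p$ dominates alone. Since CT is a trace, $\mathrm{CT}\log$ is additive on elements of $\mathcal A_\xi$ at distance less than 1 from 1. It vanishes on the trinomial divided by its $p$-th term, because the other two exponents span a strictly convex cone. So
$$a_p=a'_p\exp(\mathrm{CT}\log U+\mathrm{CT}\log V).$$
The last factor does not depend on $p$, and can be absorbed into $V$. ∎

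### 5.2 Gluing the local solutions

Put $\tilde a_{(\alpha,\beta)}=\omega^{\alpha+\beta}a_{(\alpha,\beta)}$. Let $\chi_v$ be the character of $\mathbb Z^2$ with $\chi_v(p'-p)=\tilde a_p/\tilde a_{p'}$ for $p,p'\in v$. Then $|\chi_v|=e^{\xi_v}$.

On side $i$ of $v$, let $Y^m$ act by $\chi_v(m)\rho_i(Y^m)$. For distinct $p,p'\in v$, the element $(a_p\mathbf x^p)^{-1}a_{p'}\mathbf x^{p'}$ then acts as
$$\omega^{-2k(p,p')}\rho_i(Y^{p'-p})=-q^{k(p,p')}\rho_i(Y^{p'-p}).$$
On a leg this is the action (5). The formula also shows that $\sum_{p\in v}a_p\mathbf x^p$ annihilates $\phi_{\mathbf k(v)}$, where $\mathbf k(v)$ lists the numbers $k(p,p')$ of the three sides.

**The map $\iota_e$ intertwines the actions on the two sides of $e$.** Let $e=(p\to p')$ be a side of $v$, and let $v'$ be the other triangle. The element $Y^{p'-p}$ has the same eigenvalue on $t^k$ in $v$ as on $t^{-k}$ in $v'$. For $m=r-p'$, formula (7) gives
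$$Y^mt^k=\chi_v(m)\,q^{k+1/2}t^{k+1}\ \text{ in }v,\qquad Y^mt^{-k}=\chi_{v'}(m)(-1)^fq^{(1-f)(k+1/2)}t^{-k-1}\ \text{ in }v'.$$
These agree under $\iota_e$ because
$$\gamma_e(k+1)/\gamma_e(k)=z_eq^{-f(k+1/2)},\qquad\chi_{v'}(m)/\chi_v(m)=a^{C_e}=Q_e.$$

Now put
$$\Psi^v=U_v^{-1}\phi_{\mathbf k(v)}.$$
This is a triple of bounded two-sided series with $H\Psi^v=0$. Its coefficients at $\mathbf k(v)$ have absolute value 1. Every $Y^m\Psi^v$ is a uniform limit of elements of $W_v$, so it kills $P_v$.

**The local solutions match along edges.** Fix a side $p\to p'$ of $v$, and put $k_0=k(p,p')$. For small $\delta>0$, the point
$$\xi=\xi_v-\delta\,(p'-p)\wedge(\cdot)$$
lies on the dual edge. The algebra $\mathcal A_\xi$ acts on the series for which $\sup_k|\phi_k|e^{-\delta k}$ is finite, with operator norm at most $|\cdot|_\xi$. By Lemma 4, the component of $\Psi^v$ on this side is such a series.

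Write
$$(a_p\mathbf x^p)^{-1}H=\Lambda+R,\qquad\Lambda=1+(a_p\mathbf x^p)^{-1}a_{p'}\mathbf x^{p'}.$$
Then $|R|_\xi<1$ on the whole open dual edge, and $\Lambda t^k=(1-q^{k_0-k})t^k$. Let $\Lambda^+$ vanish on $t^{k_0}$ and invert Λ on the other modes. It has norm 1. So any solution of $H\phi=0$ of finite norm equals
$$\phi_{k_0}\sum_{n\ge0}(-\Lambda^+R)^n\,t^{k_0},\tag{10}$$
and this series does not depend on δ.

On an internal edge, the same argument applies in $v'$ with the same Λ and $R$. Since $\iota_e$ intertwines these operators, it maps the component of $\Psi^v$ to a nonzero multiple of the component of $\Psi^{v'}$. On a leg, $R$ does not lower modes, because Δ lies on one side of the leg. So there (10) has lowest mode $k_j$.

Glue the triangles as in §4. At each contraction, choose $\sigma_e$ so that the two components, with the signs from Lemma 3(b), match exactly under $\iota_e$. They then also match after applying any $Y^m$. This choice defines $s$.

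By Lemma 3 we obtain a vector $\Psi=(\Psi_1,\dots,\Psi_N)$ such that
$$H\Psi_j=0,\qquad\Psi_j\text{ has lowest mode }k_j,\qquad\mathcal A\Psi\text{ kills }\tau.$$

The vector Ψ vanishes on $S^\circ$. For $S\subset S^\circ$, evaluating $\psi(\Psi)\tau=0$ at $S\cup(j,k_j)$ gives part 4 of Theorem B. For $B\subset S^\circ$, evaluating it at $B\cup\{\mathfrak m,\mathfrak m'\}$ shows that
$$\big(\operatorname{sg}(B,\mathfrak m)\,\tau(B\cup\mathfrak m)\big)_{\mathfrak m\notin B}\ \text{ is a multiple of }\Psi.\tag{11}$$
The components of this vector are $\pm\Phi_{B,j}$, which gives part 1. It remains to show that the multiple is nonzero for some $B$.

### 5.3 Non-vanishing

**Lemma 5.** *For all $Q$ and $s$, the state τ is nonzero.*

*Proof.* We first show that the functions $S_3\mapsto P_v(S_1,S_2,S_3)$, indexed by $(S_1,S_2)$, are linearly independent over $\mathbb C(q^{1/6})$. Fix $n_3$. After removing nonzero factors, these functions become
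$$\nu\mapsto q^{-n_2|\nu|}\sum_\eta s_{\lambda^t/\eta}(q^{-\nu-\rho})\,s_{\mu/\eta}(q^{-\nu^t-\rho}),$$
indexed by $(n_2,\lambda,\mu)$. The sums are polynomials in the $\mathsf p_l(\nu)$, $l\ne0$, with linearly independent top-degree parts.

The functions $q^{-|\nu|}$ and $\mathsf p_l(\nu)$ are algebraically independent. Indeed, on partitions with at most $L$ rows they equal $\prod t_i$ and $\sum t_i^l$ up to constants, where $t_i=q^{-\nu_i+i-1/2}$. These points $(t_i)$ are Zariski dense in the $L$-dimensional torus. For large $L$, any finitely many of these symmetric functions are independent. This proves the linear independence.

We now show by induction that contracting any set of triangles along their common edges gives a nonzero function. Choose a triangle $v$ in the set with a free side, say the third. Fix the diagrams on all other free sides. The contraction is then
$$\sum_{S_1,S_2}\beta(S_1,S_2)\,P_v(S_1,S_2,S_3),$$
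where β tends to zero. By induction we can choose the fixed diagrams so that $\beta\ne0$.

Scale so that $\max|\beta|=1$, and reduce modulo the maximal ideal of $\mathbb K$. If the contraction vanished, we would get a finite nontrivial relation among the functions above, over an extension of $\mathbb C(q^{1/6})$. This is impossible. ∎

**Lemma 6.** *The image of the restriction map $\mathcal A\Psi\to\mathbb K^{\oplus S^\circ}$ has codimension at most $g$.*

*Proof.* Number the sides of the polygon Δ cyclically by $E=1,2,\dots$, with primitive directions $u_E$. Let η be a linear functional vanishing on the image. Write $\eta=\sum\eta_E$ according to the side containing the leg, and put $\theta_E(R)=\eta_E(R\Psi)$ for $R\in\mathcal A$. Then $\sum\theta_E=0$. Each $\theta_E$ vanishes on $\mathcal AH$, and on the $Y^m$ with $u_E\wedge m\ge0$.

If $\theta_E=0$, then $\eta_E=0$. Indeed, by strict concavity, the eigenvalues of $Y^{u_E}$ on the lowest modes of the legs in $E$ have distinct absolute values. So polynomials in $Y^{u_E}$ separate these modes. Applying further the $Y^m$ with $u_E\wedge m<0$ gives a triangular spanning set for the modes of $S^\circ$ on these legs.

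Attach the functional $\Theta_E=\theta_1+\dots+\theta_E$ to the corner between sides $E$ and $E+1$. If $u_E\wedge m\ge0$, the functionals at the two ends of $E$ agree on $Y^m$. For given $m$, these sides form a nonempty cyclic interval. So their corners all give the same value, which we call $\Theta(Y^m)$.

If $-m$ is not an interior point of Δ, then $m+\Delta$ lies in one of the half-planes $u_E\wedge(\cdot)\ge0$. Hence $\Theta(Y^mH)=\Theta_E(Y^mH)=0$. It suffices to show that $\eta=0$ when the remaining $g$ numbers $\Theta(Y^mH)$ vanish too.

In that case $\Theta-\Theta_E$ vanishes on $\mathcal AH$. It is supported in the cone where $u_E\wedge m<0$ and $u_{E+1}\wedge m<0$. If it is nonzero, take $m$ in its support maximizing $(u_E+u_{E+1})\wedge m$. The corner $p$ between $E$ and $E+1$ is the unique minimum of this linear form on Δ. So $(\Theta-\Theta_E)(Y^{m-p}H)$ has exactly one nonzero term, a contradiction.

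Thus all the $\Theta_E$ are equal. Hence all the $\theta_E$ vanish, and $\eta=0$. ∎

By Lemma 6, we can remove $g$ modes from $S^\circ$ to get $B$ such that $\mathcal A\Psi\to\mathbb K^{\oplus B}$ is onto. Put $S_0=B\cup(1,k_1)$. Since Ψ vanishes on $B$ but not at $(1,k_1)$, restriction to $S_0$ is also onto.

Lemmas 1 and 5 now give $\tau(S_0)\ne0$. With (11), this proves part 2.

If $w\in\mathcal A\Psi$ vanishes on $S_0$, then evaluating $\psi(w)\tau=0$ at $S_0\cup\mathfrak m$ gives $w_{\mathfrak m}=0$. So restriction to $S_0$ is bijective, and Lemma 1 gives part 3. ∎

## 6. Proof of Theorem C

### 6.1 Parts 1 and 2

The form $\langle h,h',h''\rangle$ is symmetric. Indeed, by §4 it is a sum of edge terms $-f\,nn'n''$ and triangle terms $-\sum_in_in_i'n''_{i-1}$. A triangle term is symmetric because $n'_in''_{i-1}-n''_in'_{i-1}$ is independent of $i$, and $\sum n_i=0$.

Replace $h$ by $h+h_0$ in the summand of $\tau(n)$. By symmetry, the result is the summand with parameters $q^{d(h_0)}Q$, multiplied by
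$$\text{const}\cdot\prod_jq^{d_j(h_0)n_j^2/2}\cdot\Big[q^{\langle h,h_0,h_0\rangle/2}\prod_ez_e^{n_e(h_0)n_e(h)}\Big].\tag{12}$$
The bracket is a character of $h$. Its interior part rescales $s$. The rest of (12) is a *separable* function $G(n)=\prod_jG_j(n_j)$.

Consider an edge of $\tilde\Gamma$ with black node $\mathsf b$, white node $\mathsf w$ and faces $F,F'$. If its zigzags are $i$ and $j$, then
$$\mathbf d\mathsf b=\mathbf dF+\epsilon_i=\mathbf dF'+\epsilon_j,\qquad\mathbf d\mathsf w=\mathbf dF-\epsilon_j=\mathbf dF'-\epsilon_i.\tag{13}$$
So $G(\mathbf dF)G(\mathbf dF')=G(\mathbf d\mathsf b)G(\mathbf d\mathsf w)$. Multiplying τ by a separable function is therefore a gauge transformation of the edge weights, and does not change the $X_F$. This proves part 2.

Now let $h_0=\ell$ be affine, so that $d_e(\ell)=0$. If $h$ is supported in the interior, then for every $h'$,
$$\sum_en_e(h)n_e(\ell)d_e(h')=\langle h,h',\ell\rangle=0.$$
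Since $d_e(b)\equiv f+1 \pmod 2$, we have $z_e=(a')^{C_e}$ with $a'_p=(-1)^{b(p)}a_p$. So the bracket in (12) has trivial interior part. Term by term, we obtain
$$\tau(n+n(\ell))=G_\ell(n)\,\tau(n),\qquad G_\ell(n)=\text{const}\cdot\prod_jA_{\ell,j}^{\,n_j}\,q^{d_j(\ell)n_j^2/2}.\tag{14}$$
Hence the $X_F$ are periodic.

Let $\ell,\ell'$ correspond to a basis of translations. The product of the $X_F$ is the alternating product of the weights around a fundamental domain. We may take its boundary to consist of two paths from a black node $\mathsf b$, together with their translates. By (14), the product is $\Omega(\mathbf d\mathsf b)^{\pm1}$, where
$$\Omega(n)=\frac{G_\ell(n+n(\ell'))\,G_{\ell'}(n)}{G_\ell(n)\,G_{\ell'}(n+n(\ell))}=\text{const}\cdot\prod_jq^{\,n_j\left(d_j(\ell)n_j(\ell')-d_j(\ell')n_j(\ell)\right)}.$$
The determinant in the exponent equals the same number $\pm1$ for every $j$. Applying (14) in both orders shows that $\Omega(n)=1$ when $\sum n_j=0$. Since $\mathbf d\mathsf b$ has sum 1, part 1 follows.

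### 6.2 Part 3

A *flow* assigns an integer to each side of each triangle, with opposite values across internal edges. We view this integer as a current leaving the triangle. The terms of $\tau(n)$ correspond to the divergence-free flows with boundary values $n$. Give a flow φ the cost
$$\mathcal E(\varphi)=-\log\Big|\prod_ez_e^{\varphi_e^2/2}\sigma_e^{\varphi_e}\Big|.$$
Choose the $|\sigma_e|$ generically. Then there is a unique cheapest flow with any given boundary values and divergences. Let $\varphi_F$ be the cheapest divergence-free flow with boundary $\mathbf dF$. Its term dominates $\tau(\mathbf dF)$.

Modulo the maximal ideal, the logarithmic Jacobian of $(Q,s)\mapsto(X_F)$ is therefore a rational matrix. It suffices to show that this matrix is injective.

Take a vector in its kernel. Let $\lambda_e$ and $\mu_e$ be the corresponding variations of $\log Q_e$ and $\log\sigma_e$, and put
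$$D(\varphi)=\sum_e\big(\lambda_e\varphi_e^2/2+\mu_e\varphi_e\big).$$
The edge function $D(\varphi_F)+D(\varphi_{F'})$ has zero alternating sum around every face. So there is a function $u$ on the nodes of $\tilde\Gamma$ with
$$D(\varphi_F)+D(\varphi_{F'})=u(\mathsf b)+u(\mathsf w).\tag{15}$$

We use the standard exchange inequality for convex flows. Decompose $\varphi-\varphi'$ into paths and cycles that follow its direction, and let $\pi$ be one of them. Convexity on each edge gives
$$\mathcal E(\varphi-\pi)+\mathcal E(\varphi'+\pi)\le\mathcal E(\varphi)+\mathcal E(\varphi').$$
For an edge as in (13), uniqueness now shows that $\varphi_{F'}-\varphi_F$ contains no cycle. So it is a simple path from leg $j$ to leg $i$.

Let $v$ be a triangle on this path. Let $\varphi_{\mathsf b,v}$ be the cheapest flow with boundary $\mathbf d\mathsf b$ and a unit source at $v$. Let $\varphi_{\mathsf w,v}$ be the cheapest flow with boundary $\mathbf d\mathsf w$ and a unit sink at $v$. Their difference contains a path from $v$ to leg $i$. Exchanging this path gives
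$$\mathcal E(\varphi_F)+\mathcal E(\varphi_{F'})\le\mathcal E(\varphi_{\mathsf b,v})+\mathcal E(\varphi_{\mathsf w,v}).$$

Conversely, cut the path $\varphi_{F'}-\varphi_F$ at $v$, and add each half to $\varphi_F$. The two resulting flows have the boundary values and divergences of $\varphi_{\mathsf b,v}$ and $\varphi_{\mathsf w,v}$. Their total cost is $\mathcal E(\varphi_F)+\mathcal E(\varphi_{F'})$. So they are those two flows, and (15) becomes
$$D(\varphi_{\mathsf b,v})-u(\mathsf b)=u(\mathsf w)-D(\varphi_{\mathsf w,v}).\tag{16}$$

Let $\Gamma_v\subset\tilde\Gamma$ consist of the edges whose path visits $v$. Equivalently, these are the edges across which $\varphi_F|_v\in\mathbb Z^2$ changes. The quantity (16) is constant on each connected component of $\Gamma_v$.

By (14), $\varphi_F|_v$ differs by a bounded amount from an invertible linear function of the position of $F$. So all complementary regions of $\Gamma_v$ are bounded. Hence $\Gamma_v$ has at most one unbounded component. Let $\Pi_v$ be the value of (16) on it.

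Take an internal edge $e$, with current measured from $v$ to $v'$, and any integer $k$. The edges of $\tilde\Gamma$ across which $(\varphi_F)_e$ jumps between $k$ and $k+1$ separate two half-planes. They therefore contain an unbounded connected set, which lies in both $\Gamma_v$ and $\Gamma_{v'}$. On such an edge, $\varphi_{\mathsf b,v}$ and $\varphi_{\mathsf b,v'}$ differ only at $e$, where they equal $k+1$ and $k$. Hence
$$\Pi_v-\Pi_{v'}=\lambda_e\big(k+\tfrac12\big)+\mu_e\qquad\text{for all }k.$$
So $\lambda_e=0$, and μ sums to zero around each interior point. The variation of $(Q,s)$ is therefore zero, which proves part 3.

### 6.3 Part 4

The two edges at a two-valent node have equal weights. So contraction and expansion do not change the $X_F$.

**Spider moves.** Let the zigzags at the corners of a square face be $i,j,k,l$ in order, with $i,k$ at the black corners. The ordering of zigzags at these two black nodes shows that $\{i,k\}$ separates $\{j,l\}$ in the cyclic order of the legs.

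For a suitable $m$, the face has Abel image $m+\epsilon_j+\epsilon_l$ before the move and $m+\epsilon_i+\epsilon_k$ after it. By (13), its two pairs of opposite neighbours carry $\tau_{ij},\tau_{kl}$ and $\tau_{il},\tau_{jk}$. So (3) is exactly the cluster exchange relation. The variables $X_F=\prod\tau^{\varepsilon}$ therefore change by the corresponding mutation.

**$R$-matrix moves.** Such a move exchanges two parallel zigzags α and β that bound a cyclic chain of $L$ hexagons [GR]. Lift the chain to faces $F_i$, $i\in\mathbb Z$. Let $F_i^\pm$ be the other faces at the two ends of the edge between $F_i$ and $F_{i+1}$, with $F_i^+$ at the black end, across α.

Write $\tau_i$ and $\tau_i^\pm$ for the values of τ on these faces. Let $\tau'_i=\tau(\mathbf dF_i-\epsilon_\alpha+\epsilon_\beta)$ be the value on $F_i$ after the move.

Apply (3) to α, β and the two zigzags crossing the edge between $F_i$ and $F_{i+1}$. The cyclic order of these four legs is independent of $i$, and α, β are adjacent in it. We get
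$$\zeta_i-\zeta_{i+1}=\pm\vartheta_i,\qquad\text{where }\ \zeta_i=\frac{\tau'_i}{\tau_i},\quad\vartheta_i=\frac{\tau_i^+\tau_i^-}{\tau_i\tau_{i+1}},$$
with a sign independent of $i$. Number the chain so that $X_i:=X_{F_i}=\vartheta_i/\vartheta_{i-1}$.

The α and β coordinates of $\mathbf dF_i$ are constant along the chain. So (14) gives $\zeta_{i+L}=\Lambda\zeta_i$ for a constant Λ, which must equal $X_1\cdots X_L$. By parts 1 and 3, Λ is not identically 1. Summing over a period gives
$$(1-\Lambda)\,\zeta_i=\pm\vartheta_iK_i,\qquad K_i=1+X_{i+1}+X_{i+1}X_{i+2}+\dots+X_{i+1}\cdots X_{i+L-1}.$$
Hence $X_i$ becomes
$$X_i\,\frac{\zeta_{i-1}}{\zeta_{i+1}}=\frac{K_{i-1}}{X_{i+1}K_{i+1}},$$
and $X_{F_i^\pm}$ acquires the factor $\zeta_{i+1}/\zeta_i=X_{i+1}K_{i+1}/K_i$. These are the formulas of the cluster $R$-matrix [ILP]. ∎

## 7. Proof of Theorem D

Let $r_k$ be the denominators of the continued fraction convergents of θ. The Brjuno condition is
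$$\sum_kr_k^{-1}\log r_{k+1}<\infty,$$
and it holds for almost every θ. Let $\|\cdot\|$ denote distance to $\mathbb Z$.

Since $\|h\theta\|>1/(2r_k)$ for $0<h<r_k$, the elements of
$$I_k=\{h\ge0:\ \|h\theta\|<1/(4r_k)\}$$
are at least $r_k$ apart.

In row $i$ of a partition λ, the boxes whose arm is at least their leg have distinct hook lengths, all at most $2\lambda_i$. The analogous statement for the other boxes holds in columns. So at most $4|\lambda|/r_k$ hook lengths lie in $I_k$, and
$$\sum_{\text{hooks }h}\log\frac1{\|h\theta\|}\le|\lambda|\Big(\log4r_0+4\sum_k\frac{\log4r_{k+1}}{r_k}\Big).$$
The hook formula now gives
$$2^{-|\lambda|}\le|s_\lambda(q^{-\rho})|\le R_0^{|\lambda|}$$
for a constant $R_0$.

Littlewood–Richardson coefficients are at most $2^{|\lambda|}$. So $s_{\lambda/\eta}(q^{-\rho})$ and $C_{\lambda\mu\emptyset}$ grow at most exponentially in the sizes of the partitions. By cyclic symmetry, so does
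$$s_\lambda(q^{-\nu-\rho})=C_{\lambda^t\emptyset\nu}\big/s_{\nu^t}(q^{-\rho}).$$
Expanding the skew Schur functions in (1) once more, we get
$$|C_{\lambda\mu\nu}|\le R^{|\lambda|+|\mu|+|\nu|}$$
for a constant $R$.

All powers of $q$ have modulus one, and $\sum_en_e(h)^2$ is positive definite in the interior values of $h$. So (2) converges absolutely for $|Q_e|<R^{-2}$, and the formal identities proved above hold for its sum.

For part 3 of Theorem C, let $(\log|Q|,\log|\sigma|)$ tend to infinity along a generic ray as in §6.2. Each $\tau(\mathbf dF)$ is then asymptotic to its dominant term. So the logarithmic Jacobian tends to the injective matrix found there. ∎
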